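\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\II{{\mathbb I}}
\newcommand\cI{{\mathcal I}}
\newcommand\cF{{\mathcal F}}
\newcommand\dist{{\rm dist}}
\newcommand\vol{{\rm vol}}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{center}{\bf\Large Optimal exponents in the strong invariance principle for commuting toral endomorphisms and diagonal actions}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip10pt
{\it Key words}: Strong approximation, higher rank actions, toral endomorphisms, lattice point counting.

\begin{center}{\bf Abstract}\end{center}
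Let $r\ge2$, and consider either $r$ commuting endomorphisms of a torus forming a totally ergodic action, or a diagonal ${\mathbb Z}^r$-action on a finite volume quotient of a simple Lie group. Let $f\in{\mathbb L}^p$, $p>2$, have a H\"older modulus of continuity in ${\mathbb L}^2$. We approximate the ergodic sums of $f$ over all rectangles in a cube of volume $n$ by sums of independent Gaussian variables, with an almost sure error $n^{\max(1/p,\,1/2-1/(2r))}$ times a power of $\log n$. Both exponents are optimal, the second one for every nondegenerate $f$. As an application, we obtain the central limit theorem and the law of the iterated logarithm for counting generic lattice points by a product of $d$ linear forms, for every $d\ge3$.

\section{Introduction}

Let $T$ be an ergodic automorphism of the torus ${\mathbb T}^d$, and let $f$ be a centered function on ${\mathbb T}^d$. A strong invariance principle compares the sums $f\circ T+\cdots+f\circ T^n$, almost surely, with sums of independent identically distributed (iid) Gaussian variables. Le Borgne \cite{LB} proved such a result under a condition on the Fourier coefficients of $f$. Dedecker, Merlev\`ede and P\`ene \cite{DMP} obtained the error $o(n^{1/p}\log n)$ for $2<p\le4$. The restriction $p\le4$ comes from the martingale embedding. It is absent in the iid case \cite{KMT}, and it has since been removed for functions of iid sequences \cite{BLW} and for many hyperbolic systems \cite{Ko,CDKM}.

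This paper deals with $r\ge2$ commuting transformations. The simplest example is the field $f(2^{n_1}3^{n_2}x)$ on the circle. The central limit theorem is known for such fields: see Fukuyama and Petit \cite{FP} for the circle, Levin \cite{Le} and Cohen and Conze \cite{CC} for tori, and Bj\"orklund and Gorodnik \cite{BG1} for homogeneous spaces. Philipp \cite{Ph} proved a strong approximation for the sums of $\cos(2\pi m_kx)$, where $(m_k)$ lists a finitely generated semigroup of integers in increasing order. To our knowledge, the optimal exponent was not known for any of these actions.

For random fields, sharp results are available when there is independence to work with. Rio \cite{Ri} treated iid arrays. Recently Bonnerjee and Karmakar \cite{BK} obtained the error $N^{\max(r/p,(r-1)/2)}$, up to logarithms, for functions of an iid field summed over rectangles of side at most $N$. These results do not apply here. Our actions have zero entropy, so that $(f\circ T^n)$ is not a function of an iid field. In the example above, $O(N)$ binary digits of $x$ essentially determine all the $N^2$ terms of a square.

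We show in Theorem \ref{main} that the same error can nevertheless be reached. In terms of the volume $n=N^r$, it is
$$
n^{\max\left(\frac1p,\ \frac12-\frac1{2r}\right)}(\log n)^\kappa\,.
$$
Theorem \ref{lower} shows that both exponents are optimal. In particular, for two commuting automorphisms the exponents $1/p$, $p\le4$, of \cite{DMP} remain valid, and $n^{1/4}$ is now a true limit: it cannot be improved for any nondegenerate observable, however smooth.

Since Theorem \ref{main} allows unbounded functions on noncompact spaces, it applies to the geometry of numbers. Bj\"orklund and Gorodnik \cite{BG2} proved a central limit theorem for the number of points of a random lattice in a domain defined by a product of $d\ge9$ linear forms. They had announced it for $d\ge4$ in \cite{BG0}, and they ask in \cite{BG2} for the generic order of growth of the error in such counting problems. Corollary \ref{count} gives the central limit theorem and the exact order of growth for these domains, for all $d\ge3$.

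\section{Invariance principles for commuting transformations}

Throughout, $r\ge2$, $X=G/\Gamma$ carries its invariant probability $\mu$, and $(T^n)_{n\in\II}$ is an action of one of the following two types.

\medskip
\noindent{\bf (A) Toral actions.} Here $G={\mathbb R}^d$ and $X={\mathbb T}^d$. Let $A_1,\dots,A_r$ be commuting integer matrices with nonzero determinants. We assume total ergodicity: for $n\in{\mathbb Z}^r\setminus\{0\}$, no eigenvalue of $A^n=A_1^{n_1}\cdots A_r^{n_r}$ is a root of unity. We set $T^nx=A^nx$ and $\II={\mathbb N}^r$. If all the determinants are $\pm1$, one may also take $\II={\mathbb Z}^r$. No hyperbolicity, irreducibility or diagonalizability is assumed.

\medskip
\noindent{\bf (B) Diagonal actions.} Here $G$ is a connected simple Lie group with finite center, and $\Gamma$ is a lattice, cocompact or not. Let $H_1,\dots,H_r$ be linearly independent elements of a maximal split abelian subalgebra $\mathfrak a$. We set $a^n=\exp(\sum n_jH_j)$, $T^nx=a^nx$ and $\II={\mathbb Z}^r$.

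\medskip
We equip $G$ with a right invariant Riemannian distance, and $X$ with the quotient distance. Our regularity condition on $f:X\to{\mathbb R}$ is that, for some positive $R$ and $\zeta$,
\beq\label{H}
\|f\circ\gamma-f\|_2\le R\,\dist(\gamma,e)^\zeta\quad\text{for all }\gamma\in G\,.
\eeq
On the torus, this amounts to the polynomial decay of the Fourier tails $\sum_{|k|\ge b}|\hat f(k)|^2$, which is one of the assumptions of Theorem 2.2 in \cite{DMP}. It holds for H\"older functions and for indicators of boxes.

We write $\II_N=\II\cap[-N,N]^r$, $S_E(f)=\sum_{n\in E}f\circ T^n$ and $Z_E=\sum_{n\in E}Z_n$. For centered $f$, the covariance $c_f(h)=\E(f\circ T^n\cdot f\circ T^{n+h})$ does not depend on $n$. Given convex functions $\theta_1,\dots,\theta_q$ on ${\mathbb R}^r$, let $\mathcal C$ be the class of all the sets
$$
\{n\in\II:\ \theta_1(n)\le t_1,\dots,\theta_q(n)\le t_q\}\,,\qquad t_1,\dots,t_q\in{\mathbb R}\,.
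$$
The functions $\pm n_j$ give all the rectangles. Simplices and centered balls are other examples.

\begin{Theorem}\label{main}
Consider an action of type {\rm(A)} or {\rm(B)}. Let $2<p\le 2r/(r-1)$, and let $f\in{\mathbb L}^p$ be centered and satisfy \eqref{H}. Then the series $\sigma^2=\sum_{h\in{\mathbb Z}^r}c_f(h)$ converges absolutely. On an extension of $(X,\mu)$ there are iid ${\mathcal N}(0,\sigma^2)$ variables $(Z_n)_{n\in\II}$ such that
\beq\label{asip}
\max_{E\in\mathcal C,\ E\subset\II_N}|S_E(f)-Z_E|=O\big(N^{r/p}(\log N)^\kappa\big)\quad\text{almost surely},
\eeq
where $\kappa$ depends only on $r$ and $q$.
\end{Theorem}

For $p=2r/(r-1)$, and so for all bounded $f$ satisfying \eqref{H}, the error is $N^{(r-1)/2}(\log N)^\kappa$. We make no attempt to optimize $\kappa$. The powers of $N$ are optimal.

\begin{Theorem}\label{lower}
Consider an action of type {\rm(A)} or {\rm(B)}.
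\begin{itemize}
\item[1.] Let $f\in{\mathbb L}^2$ satisfy \eqref{H}. Let $(E_k)$ be an increasing sequence of sets such that $E_k\subset\II_{Ck}$ and $|E_k\setminus E_{k-1}|\ge ck^{r-1}$ for some $c,C>0$, for instance $E_k=\{0,\dots,k\}^r$. For every coupling with a nondegenerate iid Gaussian field,
$$
\liminf_{N\to\infty}N^{-(r-1)/2}\max_{k\le N}|S_{E_k}(f)-Z_{E_k}|>0\quad\text{almost surely}.
$$
\item[2.] For $p>2$ and $0<\varepsilon<r/p$, there is a centered $f\in{\mathbb L}^p$ satisfying \eqref{H} such that, for every coupling with an iid Gaussian field, $\max_{n\in\II_N}|f\circ T^n-Z_n|\ge N^{r/p-\varepsilon}$ with probability tending to one.
\end{itemize}
\end{Theorem}

The first corollary concerns the sequences studied in \cite{Ph,FP}.

\begin{Corollary}\label{HLP}
Let $m_1<m_2<\cdots$ be the semigroup generated by $r\ge2$ multiplicatively independent positive integers. Let $f$ be a bounded centered function on $\mathbb T$ satisfying \eqref{H}. There is a coupling with iid ${\mathcal N}(0,\sigma^2)$ variables such that
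$$
\max_{k\le n}\Big|\sum_{i\le k}\big(f(m_ix)-Z_i\big)\Big|=O\big(n^{\frac12-\frac1{2r}}(\log n)^\kappa\big)\quad\text{almost surely}.
$$
If $\sigma>0$, no coupling gives the error $o(n^{\frac12-\frac1{2r}})$.
\end{Corollary}

For the second one, fix a compact interval $I\subset\,]0,\infty[$ of length $|I|>0$, and set
$$
\Omega_t=\{x\in\,]0,t[^d:\ x_1\cdots x_d\in I\}\,,\qquad v_t=\vol(\Omega_t)\asymp(\log t)^{d-1}\,.
$$
Products of arbitrary independent linear forms reduce to this case by a change of variables.

\begin{Corollary}\label{count}
Let $d\ge3$, and let $\Lambda$ be a Haar distributed unimodular lattice of ${\mathbb R}^d$. Set $\varsigma^2=|I|^{-1}\sum|i^{-d}I\cap j^{-d}I|\ge1$, the sum being over coprime positive integers $i,j$. For every $\gamma>\max(\frac1d,\frac12-\frac1{2(d-1)})$, there is a coupling with a standard Brownian motion $W$ such that
$$
\#(\Lambda\cap\Omega_t)=v_t+\varsigma W(v_t)+O(v_t^\gamma)\quad\text{almost surely}.
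$$
Consequently $(\#(\Lambda\cap\Omega_t)-v_t)/\sqrt{v_t}$ converges in law to ${\mathcal N}(0,\varsigma^2)$, and for almost every $\Lambda$,
$$
\limsup_{t\to\infty}\ \pm\,\frac{\#(\Lambda\cap\Omega_t)-v_t}{\sqrt{2v_t\log\log v_t}}=\varsigma\,.
$$
\end{Corollary}

The last statement sharpens, for these domains, Schmidt's general bound $O(v_t^{1/2+\varepsilon})$ \cite{Sc}.

\medskip
To prove Theorem \ref{main}, we run a Brownian motion along an expanding direction of the action. The sums over all dyadic pieces of a cube then become the final value of one martingale of large dimension. It has about $N$ steps, each of size $N^{r/p}$ up to logarithms. Its bracket fluctuates too much for a Skorokhod embedding, which would lose a factor $N^{1/4}$. In the Appendix we avoid this loss by multiplying the increments by predictable matrices, chosen so that later steps correct the fluctuations of earlier ones.

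Several ingredients are classical. Brownian martingales are a standard tool for lacunary series \cite{BM}. Gundy and Varopoulos \cite{GV} proved moment inequalities for the frequencies $2^{n_1}3^{n_2}$ by martingale methods. The separation of such frequencies by Baker's theory is used in \cite{Ph}, and dyadic decompositions of index sets in \cite{Ri,BK}. Eldan, Mikulincer and Zhai \cite{EMZ} couple a continuous martingale with a Gaussian vector by comparing brackets.

\section{Proofs}

We take $N$ large, and set $L=\log N$ and $b=N^{r/p}$. The assumption on $p$ in Theorem \ref{main} gives $p\le4$ and $N^{r-1}\le b^2$. The positive constants $c,C$ never depend on $N$. We write $u\ll v$ if $u\le Cv$, and $u\lesssim v$ if $u\le CL^\kappa v$ with $\kappa$ depending only on $r$ and $q$. A quantity is {\it negligible} if it is $O(N^{-k})$ for every $k$, uniformly in the other parameters. Finally, $\phi_n=\phi\circ T^n$.

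\subsection{Expanding directions and first reductions}

{\bf Type (A).} Let $\mathcal V$ be a minimal nonzero subspace of ${\mathbb Q}^d$ invariant under the $A_j$. It defines a subtorus ${\mathbb T}_0$, and we let $\cI$ be the $\sigma$-field of the quotient $X/{\mathbb T}_0$. By Schur's lemma the restrictions of the $A_j$ to $\mathcal V$ generate a number field $K$. We identify $\mathcal V$ with $K$, so that $A^n$ acts as multiplication by $\lambda^n=\prod\lambda_j^{n_j}$, where the $\lambda_j$ are algebraic integers.

For $k\in{\mathbb Z}^d$, define $\beta(k)\in K$ by $\langle k,y\rangle={\rm Tr}(\beta(k)y)$ for $y\in\mathcal V$. The map $\beta$ is additive, and $\beta((A^n)^\top k)=\lambda^n\beta(k)$. The operator $\E(\cdot|\cI)$ keeps exactly the characters $e_k$ with $\beta(k)=0$, so it commutes with the action. If $\beta(k)\ne0$, its logarithmic height is $O(\log(2+|k|))$. Hence, for every place $v$ of $K$,
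\beq\label{height}
\big|\log|\beta(k)|_v\big|\ll\log(2+|k|)\,.
\eeq
Let $\chi_v(n)=\log|\lambda^n|_v$. Only finitely many of these linear forms are nonzero. By total ergodicity and the theorems of Kronecker and Northcott, $n\mapsto(\chi_v(n))_v$ is injective on ${\mathbb Z}^r$ with discrete image. So the $\chi_v$ span the dual of ${\mathbb R}^r$.

A {\it direction} is a pair $(u,\chi)$, where $\chi=\chi_v\ne0$ for an archimedean place $v$, and $u_s$ is the translation by $s\in K_v\subset\mathcal V\otimes{\mathbb R}$. Here $K_v$ is $\mathbb R$ or $\mathbb C$.

\medskip
\noindent{\bf Type (B).} Let $\cI$ be trivial. For each root $\alpha$ which does not vanish on all the $H_j$, choose a nonzero root vector $U$. This gives a direction, with $u_s=\exp(sU)$ and $\chi(n)=\alpha(\sum n_jH_j)$. These forms $\chi$ span the dual of ${\mathbb R}^r$.

Since $G$ is simple of real rank at least two, matrix coefficients decay exponentially (see \cite[Section 3]{KS} and \cite[Section 3]{KM}). Precisely, there are $l$ and $\delta>0$ such that
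\beq\label{mix}
|{\rm Cov}(\phi\circ\gamma,\psi)|\ll\|{\rm Ad}\,\gamma\|^{-\delta}\|\phi\|_{2,l}\|\psi\|_{2,l}\,,
\eeq
where $\|\cdot\|_{2,l}\ll\|\cdot\|_{C^l}$ is the ${\mathbb L}^2$ Sobolev norm of order $l\geq1$. Recall that $\|{\rm Ad}\,a^h\|\gg e^{c|h|}$, $\|{\rm Ad}\,u_s\|\gg1+|s|$ and $\|\phi\circ\gamma\|_{C^l}\ll\|{\rm Ad}\,\gamma\|^l\|\phi\|_{C^l}$.

\medskip
In both cases there are finitely many directions. They preserve $\mu$ and fix the $\cI$-measurable functions. Moreover, for $n\in\II$,
\beq\label{renorm}
T^nu_s=u_{\lambda(n)s}T^n\ \text{ with }|\lambda(n)|=e^{\chi(n)}\,,\qquad\max_\chi\chi(n)\ge c|n|\,,
\eeq
the maximum being over the directions. For type (A), the last bound follows from the product formula, since $\chi_v\le0$ on $\II$ at the finite places. For type (B), it holds because the roots come in opposite pairs.

If $f$ is centered and satisfies \eqref{H}, then
\beq\label{cov}
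|c_f(h)|\ll e^{-c|h|}\,,
\eeq
with constants depending on $f$ only through $R$, $\zeta$ and a bound on $\|f\|_2$. Indeed, smooth $f$ at scale $e^{-\varepsilon|h|}$ for a small $\varepsilon$. For type (B), apply \eqref{mix}. For type (A), put $f''=\E(f|\cI)$ and $f'=f-f''$, so that $c_f=c_{f'}+c_{f''}$. By \eqref{height}, a relation $\lambda^h\beta(k)=-\beta(k')\ne0$ forces $|h|\ll\log(2+|k|+|k'|)$. This proves \eqref{cov} for $f'$, and $f''$ is handled by induction on $d$.

Theorem \ref{main} reduces to the following statement.

\begin{Proposition}\label{prop}
Under the assumptions of Theorem \ref{main}, if $\E(f|\cI)=0$, then \eqref{asip} holds with a field $(Z_n)$ independent of $\cI$.
\end{Proposition}

For type (B) this is the theorem. For type (A), the proposition gives a field $Z'$ for $f'$. The quotient action is again of type (A), unless the quotient is a point. So induction on $d$ gives a field $Z''$ for $f''$, coupled with the image $\bar x$ of $x$ in $X/{\mathbb T}_0$. Take $Z''$ conditionally independent of $(x,Z')$ given $\bar x$. Since $Z'$ is independent of $\bar x$, it is independent of $Z''$, and $Z'+Z''$ is the required field.

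\subsection{Proof of Proposition \ref{prop}}

Call a real function $\phi$ {\it regular} if $\|\phi\|_\infty\le N^C$ and
\begin{itemize}
\item for type (A), $\phi$ is a trigonometric polynomial of degree at most $e^{CL^2}$;
\item for type (B), $\phi$ is smooth and $\|\phi\|_{C^l}\le e^{CL^2}$.
\end{itemize}
Such a function is $e^{CL^2}$-Lipschitz. Changing $C$ if necessary, $\phi^2$ and $\E(\phi|\cI)$ are regular too.

Let $\bar f=\max(-b,\min(f,b))$ and $\tilde f=\bar f-\E(\bar f|\cI)$. These functions satisfy \eqref{H} uniformly in $N$. Let $g=g^{(N)}$ be the convolution of $\tilde f$ with a probability kernel at scale $e^{-L^2}$: a Fej\'er kernel for type (A), a smooth bump on $G$ for type (B). Then $g$ is regular,
$$
\E(g|\cI)=0\,,\qquad\|g\|_\infty\le2b\,,\qquad\|g\|_p\ll1\,,
$$
and $\|g-\tilde f\|_2$ is negligible.

Put $N_j=C_02^j$ for a large integer $C_0$, and $b_j=N_j^{r/p}$. If $|f|\le\Phi\in{\mathbb L}^p$, then $|f-\tilde f|\le\Phi{\bf1}_{\Phi>b}+\E(\Phi{\bf1}_{\Phi>b}|\cI)$. Since $\sum_jb_j^{p-1}\E(\Phi{\bf1}_{\Phi>b_j})\ll\E(\Phi^p)$, we get
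\beq\label{trunc}
\sum_{n\in\II_{N_j}}|f-g^{(N_j)}|\circ T^n=o(b_j)\quad\text{almost surely}.
\eeq
The same argument gives \eqref{trunc} uniformly over $N_j^C$ functions at stage $j$, if they are dominated by the same $\Phi$ and satisfy \eqref{H} with the same constants.

For a direction $(u,\chi)$, let $W$ be a standard Brownian motion in its parameter space. Set $P_\tau\phi(x)=\E\,\phi(u_{W_\tau}x)$, the expectation being over $W$. This is a semigroup of self-adjoint contractions. The proposition will follow from four lemmas.

\begin{Lemma}\label{equi}
Let $\phi$ be regular with $\E(\phi|\cI)=0$, and let $n,m\in\II_N$.
\begin{itemize}
\item[1.] For all $\tau>0$, $\|P_\tau\phi_n\|_2\le e^{CL^2}(\tau e^{2\chi(n)})^{-c}$.
\item[2.] Assume that $|\chi(n)-\chi(m)|\le2L^3$, $|s_1|,|s_2|\le e^{2L^3-\chi(n)}$ and $\tau e^{2\chi(n)}\ge e^{L^6}$. Put $h=(\phi_n\circ u_{s_1})(\phi_m\circ u_{s_2})$. Then $\|P_\tau h-\E(h|\cI)\|_2$ is negligible.
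\end{itemize}
\end{Lemma}

\begin{Lemma}\label{rosenthal}
Let $\phi$ be regular, $E\subset\II_N$ and $\nu=L^2$. For vectors $y_n$ of a Euclidean space with $|y_n|\le1$,
$$
\Big\|\sum_{n\in E}(\phi_n-\E\phi)y_n\Big\|_\nu\lesssim|E|^{1/2}\|\phi\|_2+\|\phi\|_\infty+1\,.
$$
\end{Lemma}

\begin{Lemma}\label{condcov}
Let $F=\sum_{n\in\II_N}g_ny_n$, with $y_n\in{\mathbb R}^D$ and $|y_n|\lesssim1$. Outside an event of negligible probability, the following bound holds in operator norm:
$$
\Big\|\E(FF^\top|\cI)-\sum_{n,m}c_f(m-n)y_ny_m^\top\Big\|\lesssim b^2\,.
$$
\end{Lemma}

\begin{Lemma}\label{cell}
Let $t\ge0$ and $\tau=e^{-2t}$. Let $\Delta\subset\II_N$ be the set of integer points of a convex set, with $\chi\ge t+2L^6$ on $\Delta$. Let $x$ have law $\mu$ and be independent of $W$, and put $x'=u_{W_\tau}x$. On an extension, there are iid ${\mathcal N}(0,\sigma^2)$ variables $(Z_n)_{n\in\Delta}$, independent of $x$, such that outside an event of negligible probability
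$$
\max_{E\in\mathcal C}\Big|\sum_{n\in E\cap\Delta}(g_n(x')-Z_n)\Big|\lesssim b\,.
$$
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{equi}.} For type (A), $P_\tau e_k=\exp(-c_v\tau|\beta(k)|_v^2)e_k$ with $c_v>0$. So Item 1 follows from \eqref{height}.

For Item 2 we use the theorem on linear forms in logarithms \cite{BW,Ma}. It states that if $\gamma\in K^*$ has logarithmic height at most $\mathsf h\ge1$, and $\lambda^j\gamma\ne1$ with $j\in{\mathbb Z}^r$, then
$$
\log|\lambda^j\gamma-1|_v\ge-C\,\mathsf h\log(2+|j|)\,.
$$
The characters in $h$ have $\beta$-values $\lambda^n\beta(k)+\lambda^m\beta(k')$, where $\beta(k)$ and $\beta(k')$ are nonzero and of height $O(L^2)$. Such a value is therefore either zero, or of modulus at least $e^{\chi(n)-CL^3}$. The zero values make up $\E(h|\cI)$, and $P_\tau$ makes the rest negligible.

For type (B), let $\psi$ be centered and smooth. By \eqref{mix} and \eqref{renorm},
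\beq\label{one}
\|P_\tau\psi_n\|_2^2=\langle P_{2\tau}\psi_n,\psi_n\rangle\ll\|\psi\|_{C^l}^2\,\E(1+e^{\chi(n)}|W_{2\tau}|)^{-\delta}\ll\|\psi\|_{C^l}^2(\tau e^{2\chi(n)})^{-c}\,.
\eeq
This gives Item 1. In Item 2, $h=\phi'_n\phi''_m$, where $\phi'$ and $\phi''$ are centered translates of $\phi$ with $C^l$ norms at most $e^{CL^3}$. If $|n-m|\le L^5$, then $h-\E h=\psi_n$ with $\|\psi\|_{C^l}\le e^{CL^5}$, and \eqref{one} applies.

If $|n-m|>L^5$, then $\E h$ is negligible by \eqref{mix}. Define $\tau'\le\tau$ by $\tau'e^{2\chi(n)}=e^{L^4}$, and put $s'=e^{\chi(n)}W_{2\tau'}$ and $s''=e^{\chi(m)}W_{2\tau'}$. Then
$$
\|P_\tau h\|_2^2\le\|P_{\tau'}h\|_2^2=\E\int(\phi'\cdot\phi'\circ u_{s'})_n\,(\phi''\cdot\phi''\circ u_{s''})_m\,d\mu\,.
$$
Outside an event of negligible probability, $|s'|\ge e^{L^4/4}$ and $|s'|,|s''|\le e^{2L^4}$. In that case \eqref{mix} shows that the integral equals $\langle\phi',\phi'\circ u_{s'}\rangle\langle\phi'',\phi''\circ u_{s''}\rangle+O(e^{CL^4-cL^5})$. It also shows that the first factor is $O(e^{CL^3-cL^4})$. $\square$

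\bigskip
\noindent{\bf Proof of Lemma \ref{rosenthal}.} We first prove the square function inequality
\beq\label{SF}
\Big\|\sum_{n\in E}(\phi_n-\E\phi)y_n\Big\|_\nu\lesssim\Big\|\sum_{n\in E}\phi_n^2\Big\|_{\nu/2}^{1/2}+1\,.
\eeq
By Jensen's inequality, replacing $\phi$ by $\E(\phi|\cI)$ does not increase the right-hand side. Using induction on $d$ for type (A), we may therefore assume that $\E(\phi|\cI)=0$.

Let $\omega$ be a nonzero form $\chi_v$ for type (A), or the form of a direction for type (B). Put $j(n)=\lfloor\omega(n)/L^5\rfloor$ and $h_j=\sum_{n\in E,\,j(n)=j}\phi_ny_n$. We claim that
\beq\label{LP}
\Big\|\sum_jh_j\Big\|_\nu\le2\nu\Big\|\Big(\sum_j|h_j|^2\Big)^{1/2}\Big\|_\nu+1\,.
\eeq
We treat each parity of $j$ separately, and use Burkholder's inequality in Hilbert space \cite{Bu}, whose constant is $\nu-1$.

If $v$ is a finite place, the $k$ with $|\beta(k)|_v\le e^{(j+3/2)L^5}$ form a subgroup. By \eqref{height}, the $h_j$ of one parity are martingale differences for the $\sigma$-fields generated by these groups of characters.

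If $\omega$ comes from a direction, let $j$ run over the integers of one parity in a finite interval. Consider a Markov chain $x_j=u_{w_j}x_{j-2}$ started from $\mu$, with final state $x$. The $w_j$ are independent, and $w_j$ has the law of $W_{\tau_j}$, where $\tau_j=e^{-(2j-1)L^5}$. When $j(n)=j$,
$$
\tau_je^{2\omega(n)}\ge e^{L^5}\,,\qquad\tau_{j+2}e^{2\omega(n)}\le e^{-L^5}\,.
$$
The first bound, Lemma \ref{equi} and interpolation with ${\mathbb L}^\infty$ give $\|P_{\tau_j}\phi_n\|_\nu\le N^Ce^{-cL^3}$. The second bound and the Lipschitz property show that $\|\phi_n(x)-\phi_n(x_j)\|_\nu$ is negligible. So $h_j(x)$ differs from the martingale difference $h_j(x_j)-P_{\tau_j}h_j(x_{j-2})$ by a negligible amount in ${\mathbb L}^\nu$. This proves \eqref{LP}.

The family $(h_j)_j$ is itself a sum of the same kind, with coefficients $y_n\otimes{\bf e}_{j(n)}$, where $({\bf e}_j)$ is orthonormal. We can therefore apply \eqref{LP} successively to $r$ linearly independent forms. The resulting pieces of $E$ have $O(L^{5r})$ points each, and the Cauchy--Schwarz inequality in each piece gives \eqref{SF}.

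Finally, let $a=\|\sum_{n\in E}\phi_n^2\|_\nu$. Applying \eqref{SF} to $\phi^2$ gives $a\lesssim|E|\|\phi\|_2^2+\|\phi\|_\infty a^{1/2}+1$. Hence $a\lesssim|E|\|\phi\|_2^2+\|\phi\|_\infty^2+1$, and we insert this in \eqref{SF}. $\square$

\bigskip
By Markov's inequality, a variable exceeds $e$ times its ${\mathbb L}^\nu$ norm with negligible probability. Together with \eqref{trunc} and the Borel--Cantelli lemma, Lemma \ref{rosenthal} thus gives the following bound for thin sets. For each $j$, take at most $N_j^C$ pairs $(\phi,E)$ with $E\subset\II_{N_j}$ and $|E|\lesssim N_j^{r-1}$. Assume that the functions $\phi$ satisfy $\E(\phi|\cI)=0$, are dominated by a fixed $\Phi\in{\mathbb L}^p$, and satisfy \eqref{H} uniformly. Then almost surely, for $j$ large,
\beq\label{thin}
\max_{(\phi,E)}|S_E(\phi)|\lesssim b_j\,.
\eeq

\noindent{\bf Proof of Lemma \ref{condcov}.} By H\"older's inequality,
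$$
|c_{\tilde f}(h)-c_f(h)|\ll\|f-\tilde f\|_{p/(p-1)}\ll b^{2-p}\,.
$$
We use this for $|h|\le L^2$, and \eqref{cov} for the other $h$. Since $N^r=b^p$ and $\|g-\tilde f\|_2$ is negligible, we get $\|\E(FF^\top)-\sum c_f(m-n)y_ny_m^\top\|\lesssim b^2$. This is enough for type (B).

For type (A), \eqref{height} shows that $\E(g_ng_m|\cI)=0$ unless $h=m-n$ satisfies $|h|\le CL^2$. For such an $h$, with positive and negative parts $h^\pm$, the function $\psi=\E(g_{h^+}g_{h^-}|\cI)$ is regular, and $\E(g_ng_m|\cI)=\psi\circ T^{n-h^-}$. Moreover $\|\psi\|_\infty\ll b^2$ and $\|\psi\|_2\le\|g\|_4^2\ll b^{2-p/2}$. Apply Lemma \ref{rosenthal} to $\psi$ and to the matrices $y_ny_{n+h}^\top$, with the Hilbert--Schmidt norm. The bound is $\lesssim N^{r/2}b^{2-p/2}+b^2=2b^2$. Summing over the $O(L^{2r})$ values of $h$ ends the proof. $\square$

\bigskip
\noindent{\bf Proof of Lemma \ref{cell}.} {\it Step 1: dyadic coordinates.} For each $i\le q$, rank the distinct values of $\theta_i$ on $\Delta$, and group the ranks into dyadic intervals of a given length. This gives $O(L)$ partitions of $\Delta$ for each $i$. Taking common refinements over $i$ gives $O(L^q)$ partitions. Let $\mathcal A$ be the list of all their atoms, and let $D=|\mathcal A|\le N^C$. Each $E\cap\Delta$ with $E\in\mathcal C$ is a disjoint union of $O(L^q)$ atoms. Put
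$$
y_n=({\bf1}_A(n))_{A\in\mathcal A}\in{\mathbb R}^D\quad(n\in{\mathbb Z}^r)\,,\qquad F=\sum_{n\in\Delta}g_ny_n\,,\qquad V=\sigma^2\sum_ny_ny_n^\top\,.
$$
Then $|y_n|\lesssim1$. It suffices to construct $Y$ with law ${\mathcal N}(0,V)$, independent of $x$, such that $|F(x')-Y|_\infty\lesssim b$ outside an event of negligible probability. Indeed, we can then draw the $Z_n$ from their conditional law given $\sum Z_ny_n=Y$.

By convexity, the indicator of an atom has $O(1)$ jumps on each line parallel to an axis. Since the atoms of one partition are disjoint, it follows that for a unit vector $z$ and $|h|=1$ we have $\sum_n\langle z,y_{n+h}-y_n\rangle^2\lesssim N^{r-1}$. For general $h$, the triangle inequality gives the bound $|h|^2N^{r-1}$. Now
$$
V-\sum_{n,m}c_f(m-n)y_ny_m^\top=\frac12\sum_hc_f(h)\sum_n(y_{n+h}-y_n)(y_{n+h}-y_n)^\top\,.
$$
So \eqref{cov} and Lemma \ref{condcov} show that, outside an event of negligible probability,
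\beq\label{total}
\|\E(FF^\top|\cI)-V\|\lesssim b^2\,.
\eeq

{\it Step 2: the martingale.} For $0\le s\le\tau$, set $M_s=P_{\tau-s}F(u_{W_s}x)$. This is a bounded continuous martingale for the filtration of $x$ and $W$, with $M_\tau=F(x')$. By Lemma \ref{equi}, $M_0$ is negligible in ${\mathbb L}^2$. Let $\tau_k=\tau e^{-2kL^6}$ for $0\le k\le N$, and let $\cF_k$ be the $\sigma$-field at time $\tau-\tau_k$. Since $F$ is $e^{CN}$-Lipschitz, $M_\tau-M_{\tau-\tau_N}$ is also negligible in ${\mathbb L}^2$.

Let $\xi=(\xi_\alpha)$ be a standard Gaussian variable in the parameter space of $u$, and set
$$
\mathsf D_s^\alpha\phi=\sqrt s\,\partial_\alpha P_s\phi=\E\big(\xi_\alpha\,\phi\circ u_{\sqrt s\,\xi}\big)\,,\qquad G_s=\sum_\alpha(\mathsf D^\alpha_sF)(\mathsf D^\alpha_sF)^\top\,.
$$
The operators $\mathsf D_s^\alpha$ are contractions of every Lebesgue space. By It\^o's formula, the increment of the bracket of $M$ between the times $\tau-\tau_{k-1}$ and $\tau-\tau_k$ is
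$$
Q_k=\int_{\tau_k}^{\tau_{k-1}}G_s(u_{W_{\tau-s}}x)\,\frac{ds}s\,.\qquad\text{We put}\quad V_k=\int_{\tau_k}^{\tau_{k-1}}\E(G_s|\cI)(x)\,\frac{ds}s\,.
$$
Each interval has measure $2L^6$ for $ds/s$.

{\it Step 3: the size of $Q_k$.} Let $\Delta_s=\{n\in\Delta:|\chi(n)+\frac12\log s|\le L^3\}$. Since $\chi\neq0$, we have $|\Delta_s|\lesssim N^{r-1}\le b^2$. For $n\in\Delta\setminus\Delta_s$, $\|\mathsf D^\alpha_sg_n\|_2$ is negligible. Indeed, if $\sqrt s\,e^{\chi(n)}<e^{-L^3}$, this follows from the Lipschitz bound and $\E\xi=0$. If $\sqrt s\,e^{\chi(n)}>e^{L^3}$, it follows from $\mathsf D^\alpha_s=\sqrt2\,\mathsf D^\alpha_{s/2}P_{s/2}$ and Lemma \ref{equi}.

So, up to an error negligible in ${\mathbb L}^1$, we may replace $F$ in $G_s$ by $F^s=\sum_{n\in\Delta_s}g_ny_n$. Lemma \ref{rosenthal} gives $\|F^s\|_\nu\lesssim b$. By Minkowski's and Markov's inequalities, there is a number $B$ with $b\le B\lesssim b$ such that $\PP(\|Q_k\|>B^2)$ is negligible. As $\|Q_k\|\le N^C$ always, $\E(\|Q_k\|{\bf1}_{\|Q_k\|>B^2})$ is negligible as well.

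{\it Step 4: conditional expectations.} For $k\ge2$,
$$
\E(Q_k|\cF_{k-2})-V_k=\int_{\tau_k}^{\tau_{k-1}}\big(P_{\tau_{k-2}-s}G_s-\E(G_s|\cI)\big)(u_{W_{\tau-\tau_{k-2}}}x)\,\frac{ds}s\,.
$$
Replace $F$ by $F^s$ and expand. For $n,m\in\Delta_s$ we have
$$
(\tau_{k-2}-s)e^{2\chi(n)}\ge(e^{2L^6}-1)e^{-2L^3}\ge e^{L^6}\,.
$$
Also $\mathsf D^\alpha_sg_n\,\mathsf D^\alpha_sg_m$ is a Gaussian average of products $(g_n\circ u_{s_1})(g_m\circ u_{s_2})$, in which $|s_1|,|s_2|\le e^{2L^3-\chi(n)}$ except for a negligible part. By Item 2 of Lemma \ref{equi}, $\E\|\E(Q_k|\cF_{k-2})-V_k\|$ is negligible. For $k=1$ the sets $\Delta_s$ are empty, so $Q_1$ and $V_1$ are negligible in ${\mathbb L}^1$.

Finally, the flow $u$ fixes $\cI$. Hence $\sum_kV_k$ is the conditional expectation, given $\cI$, of the bracket of $M$ at time $\tau-\tau_N$. By Step 2, it differs from $\E(FF^\top|\cI)(x)$ by a term negligible in ${\mathbb L}^1$. By \eqref{total}, after increasing $B$, the probability that $\|\sum_kV_k-V\|>B^2$ is negligible.

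We now apply Theorem \ref{coupling} of the Appendix to $M-M_0$, after the time change sending $\tau-\tau_k$ to $k$, with $m=N$ and $\ell=L^2$. The quantity $\delta$ there is negligible, and we obtain the required vector $Y$. $\square$

\bigskip
\noindent{\bf End of the proof of Proposition \ref{prop}.} Number the directions $(u^i,\chi_i)$, and order the pairs $(j,i)$ lexicographically, with $j\ge j_0$ large. Let $\Delta_{j,i}$ be the set of $n\in\II$ such that
$$
\chi_i(n)\ge2^j+j^7\,,\qquad\chi_{i'}(n)\le2^{j+1}-j^7\ \ (i'\le i)\,,\qquad\chi_{i'}(n)\le2^j-j^7\ \ (i'>i)\,.
$$
These sets are disjoint, and $\Delta_{j,i}\subset\II_{N_j}$ by \eqref{renorm} if $C_0$ is large. Let $\mathcal R$ be the complement of their union. Suppose that $2^j<\max_i\chi_i(n)\le2^{j+1}$, and let $i$ be the last index with $\chi_i(n)>2^j$. Then $n\in\Delta_{j,i}$, unless some $\chi_{i'}(n)$ is within $j^7$ of $2^j$ or $2^{j+1}$. Hence $|\mathcal R\cap\II_N|\lesssim N^{r-1}$.

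We build a Markov chain, starting from a point $x_0$ of law $\mu$. At step $(j,i)$ we apply Lemma \ref{cell} with the direction $i$, $N=N_j$, $t=2^j$ and $\Delta=\Delta_{j,i}$. Given the current state $x$, we draw $W_\tau$ and $(Z_n)_{n\in\Delta}$ from their conditional law in that lemma, and move to $x_{j,i}=u^i_{W_\tau}x$. Every state has law $\mu$. The new Gaussian variables are independent of the current state, hence of the whole past. On $\mathcal R$ we add further independent ${\mathcal N}(0,\sigma^2)$ variables. The field $(Z_n)_{n\in\II}$ is then iid and independent of $x_0$.

Almost surely, the displacement $W_\tau$ at step $(j,i)$ has modulus at most $je^{-2^j}$ for $j$ large. So the chain converges to a point $x$ of law $\mu$. For type (A), $x$ and $x_0$ have the same image in $X/{\mathbb T}_0$. In both cases $(Z_n)$ is independent of $\cI$. For $n\in\Delta_{j,i}$ and $j$ large, \eqref{renorm} gives
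$$
\dist(T^nx,T^nx_{j,i})\ll\sum_{(j',i')>(j,i)}j'e^{\chi_{i'}(n)-2^{j'}}\ll je^{-j^7}\,.
$$
So $g^{(N_j)}_n(x)-g^{(N_j)}_n(x_{j,i})$ is negligible. By Lemma \ref{cell}, \eqref{trunc} and the Borel--Cantelli lemma, almost surely for $j$ large,
$$
\max_{E\in\mathcal C}|S_{E\cap\Delta_{j,i}}(f)-Z_{E\cap\Delta_{j,i}}|\lesssim b_j\,.
$$
A subset of $\II_N$ meets only the $\Delta_{j,i}$ with $2^j\ll N$, and the $b_j$ grow geometrically. There remain the sets $E\cap\mathcal R$ with $E\subset\II_{N_j}$, of which there are at most $N_j^C$. For these, \eqref{thin} bounds the sums of $f$, and the Gaussian tail estimate bounds the sums of the $Z_n$. This proves \eqref{asip}. $\square$

\subsection{Proof of Theorem \ref{lower}}

For Item 1, let $g$ be obtained from $f$ by truncating at level $e^{L^2}$ and smoothing at scale $e^{-L^2}$. Then $\|f-g\|_1$ is negligible. So almost surely, for $N$ large, $|S_{E_k}(f-g)|\le1$ for all $k\le N$. The functions $S_{E_k}(g)$, $k\le N$, are $e^{CN}$-Lipschitz. Fix a compact set $X_0\subset X$. On $X_0$, the vector $(S_{E_k}(g))_{k\le N}$ thus lies within sup distance one of a fixed set of $O(e^{C_1N})$ vectors, where $C_1$ does not depend on $X_0$.

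The increments $Z_{E_k}-Z_{E_{k-1}}$ with $N/2<k\le N$ are independent Gaussian variables of variance $\gg N^{r-1}$. Therefore, for any fixed vector $y$ and any small $\varepsilon$,
$$
\PP\Big(\max_{k\le N}|Z_{E_k}-y_k|\le2\varepsilon N^{(r-1)/2}\Big)\le(C_2\varepsilon)^{N/2}\,.
$$
Choose $\varepsilon$ with $C_2\varepsilon<e^{-2C_1-2}$. The union bound and the Borel--Cantelli lemma show that the lower limit is at least $\varepsilon$ almost surely on $X_0$. Compact sets exhaust $X$, so Item 1 follows.

For Item 2, fix $x_0\in X$ and $p'>p$ with $r/p'>r/p-\varepsilon/2$. Let $\phi=(\dist(\cdot,x_0)^{-\dim X/p'}-1)^+$ and $f=\phi-\E\phi$. This function is in ${\mathbb L}^p$, and it satisfies \eqref{H} because $p'>2$. Let $B_N$ be the ball around $x_0$ of measure $N^{\varepsilon-r}$. The indicators of these balls satisfy \eqref{H} uniformly. The number of $n\in\II_N$ with $T^nx\in B_N$ has mean $\asymp N^\varepsilon$. Its variance is $\lesssim N^\varepsilon$, by the trivial bound for lags at most $L^2$ and by \eqref{cov} for the others. So with probability tending to one, some $n\in\II_N$ satisfies $f(T^nx)\gg N^{(r-\varepsilon)/p'}$. This exponent exceeds $r/p-\varepsilon$, while $\max_{n\in\II_N}|Z_n|=O(\sqrt{\log N})$ almost surely. $\square$

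\subsection{Proofs of the corollaries}

{\bf Proof of Corollary \ref{HLP}.} Let $A_1,\dots,A_r$ be the generators. Apply Theorem \ref{main} with $p=2r/(r-1)$ and $\theta(n)=\sum n_j\log A_j$. The first $n$ terms of the sequence correspond to a set of $\mathcal C$ contained in $\II_N$, with $N\asymp n^{1/r}$. For the lower bound, apply Theorem \ref{lower} to $E_k=\{n\in{\mathbb N}^r:A^n\le A_1^k\}$. $\square$

\bigskip
\noindent{\bf Proof of Corollary \ref{count}.} Take $X={\rm SL}_d({\mathbb R})/{\rm SL}_d({\mathbb Z})$, $r=d-1$ and
$$
a^n={\rm diag}(e^{-n_1},\dots,e^{-n_r},e^{n_1+\cdots+n_r})\,.
$$
Let $B=\{x:\ x_1\cdots x_d\in I,\ 1\le x_i<e\text{ for }i\le r\}$. This set has volume $|I|$, and its translates $a^{-n}B$ tile $\{x\in\,]0,\infty[^d:x_1\cdots x_d\in I\}$.

For a bounded Borel subset $S$ of the positive orthant, put $f_S(\Lambda)=\#(\Lambda\cap S)-\vol(S)$. This function is centered by Siegel's formula, and it belongs to ${\mathbb L}^p$ for all $p<d$ \cite[Section 3]{EMM}. Since $d\ge3$, Rogers' formula \cite{Ro} gives
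$$
\E(f_Sf_{S'})=\sum_{i,j\ge1,\ \gcd(i,j)=1}\vol(i^{-1}S\cap j^{-1}S')\,.
$$
In particular $\|f_S\|_2^2\ll\vol(S)$. Apply this bound to the two parts of the symmetric difference of $S$ and a small translate of $S$ by the group. It shows that the functions $f_S$ satisfy \eqref{H} uniformly when $S$ is the intersection of $B$ with a box. They are all dominated by $|f_B|+2|I|$. Summing the formula over $S'=a^{-h}B$ shows that the variance of $f_B$ in Theorem \ref{main} is $\sigma^2=\varsigma^2|I|$.

Choose $p$ with $2<p<d$, $p\le2r/(r-1)$ and $1/p<\gamma$. Let $N$ be the first $N_j$ larger than $2d\log t$, and set
$$
E_t=\Big\{n:\ n_i+1\le\log t\ \ (i\le r),\quad\log(\max I)+1-\sum n_i\le\log t\Big\}\,.
$$
The tiles indexed by $E_t$ lie in $\Omega_t$, and only $O(N^{r-1})$ other tiles meet $\Omega_t$. For a given $t$, the corresponding sets $B\cap a^n\Omega_t$ take $O(1)$ values, each being the intersection of $B$ with a box. So \eqref{thin} gives, almost surely,
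$$
\big|\#(\Lambda\cap\Omega_t)-v_t-S_{E_t}(f_B)\big|\lesssim N^{r/p}
$$
for all large $t$ with $\log t\in N^{-r}{\mathbb Z}$.

By Theorem \ref{main} we may replace $S_{E_t}(f_B)$ by $Z_{E_t}$. The $E_t$ increase with $t$, so $Z_{E_t}=\varsigma W(|I|\,|E_t|)$ for a standard Brownian motion $W$. Since $|I|\,|E_t|=v_t+O(N^{r-1})$, the usual bound on Brownian increments gives $|Z_{E_t}-\varsigma W(v_t)|\lesssim N^{(r-1)/2}$ almost surely for $t$ large. Between two consecutive values of $t$ in the grid, $v_t$ changes by $O(1)$ and the counting function is monotone. The approximation therefore holds for all $t$. The last two assertions follow by taking $\gamma<1/2$. $\square$

\section{Appendix}

We prove here the Gaussian coupling used in Lemma \ref{cell}. Norms of matrices are operator norms, and $\preceq$ is the usual order on symmetric matrices. All constants are absolute.

\begin{Theorem}\label{coupling}
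Let $(M_t,\cF_t)_{0\le t\le m}$ be a continuous square integrable martingale in ${\mathbb R}^D$, with $M_0=0$ and $m$ a positive integer. Put $\cF_{-1}=\cF_0$ and $Q_k=\langle M\rangle_k-\langle M\rangle_{k-1}$. Let $V_1,\dots,V_m\succeq0$ be $\cF_0$-measurable matrices, let $V\succeq0$ be deterministic, and let $B>0$. Set
$$
\delta=\PP\Big(\Big\|\sum_kV_k-V\Big\|>B^2\Big)+\frac m{B^2}\sum_k\E\Big(\|Q_k\|{\bf1}_{\|Q_k\|>B^2}+\|\E(Q_k|\cF_{k-2})-V_k\|\Big)\,.
$$
For every $\ell\ge\log(3Dm)$ there is, on an extension, a vector $Y$ of law ${\mathcal N}(0,V)$, independent of $\cF_0$, such that
$$
\PP\big(|M_m-Y|_\infty>CB\ell^{5/2}\big)\le C(\delta+e^{-\ell})\,.
$$
\end{Theorem}

The main step is a statement about random matrices.

\begin{Proposition}\label{feedback}
Let $(Q_k)_{1\le k\le m}$ be $D\times D$ matrices adapted to a filtration $({\mathcal G}_k)$, with $0\preceq Q_k\preceq I$. Assume that each $V_k=\E(Q_k|{\mathcal G}_{k-1})$ is ${\mathcal G}_0$-measurable, and let $\ell\ge\log(3Dm)$. There are bounded ${\mathcal G}_{k-1}$-measurable matrices $U_k$ such that, with probability at least $1-Ce^{-\ell}$, we have $\max_k\|U_k\|\le2$ and
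$$
\Big\|\sum_k(U_kQ_kU_k^\top-V_k)\Big\|\le C\ell^4\,,\qquad\max_{i\le D}\sum_k\big((U_k-I)Q_k(U_k-I)^\top\big)_{ii}\le C\ell^4\,.
$$
\end{Proposition}

We shall use Tropp's version of Freedman's inequality \cite[Corollary 1.3]{Tr}. Let $(X_k)$ be a martingale of $d_1\times d_2$ matrices starting from zero, with increments $\xi_k$ of norm at most $a$. If $\sum\E_{k-1}(\xi_k\xi_k^\top)$ and $\sum\E_{k-1}(\xi_k^\top\xi_k)$ have norms at most $w$, then
\beq\label{freedman}
\PP\big(\max_k\|X_k\|\ge x\big)\le(d_1+d_2)\exp\Big(-\frac{x^2}{2w+2ax/3}\Big)\,.
\eeq

\noindent{\bf Proof of Proposition \ref{feedback}.} Write $\E_k=\E(\cdot|{\mathcal G}_k)$. Let $K=K_0\ell^4$ with $K_0$ a large constant, and put
$$
\eta_k=Q_k-V_k\,,\qquad\Sigma_k=KI+\sum_{i>k}V_i\,,\qquad J=\lceil\log_2m\rceil\,.
$$
Note that $J+1\le2\ell$, $\|\eta_k\|\le1$ and $\E_{k-1}(\eta_k^2)\preceq V_k$.

{\it Step 1: construction.} Let $t_0=0$ and $t_j=2^jK$ for $j\ge1$. For fixed $k$, put $R_j=(\Sigma_k+t_jI)^{-1}$ for $0\le j\le J$, and $R_{J+1}=R_{J+2}=0$. Let $\Pi_j=I-\Sigma_kR_j$. Thus $\Pi_j=t_jR_j$ for $j\le J$, and $\Pi_{J+1}=\Pi_{J+2}=I$. Define
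$$
v_k=-\frac12\sum_{j=1}^{J+1}\Pi_j\,\eta_k\,(R_{j-1}-R_{j+1})\,,\qquad U_1=I\,,\qquad U_{k+1}=U_k(I+v_k)\,.
$$
Then $\E_{k-1}v_k=0$. Since $\Sigma_k(R_{j-1}-R_{j+1})=\Pi_{j+1}-\Pi_{j-1}$, a telescoping sum gives
\beq\label{lyap}
v_k\Sigma_k+\Sigma_kv_k^\top=-\eta_k\,.
\eeq
We have $\|\Pi_j\|\le1$ and $\|\Sigma_k(R_{j-1}-R_{j+1})^2\|\le\|R_{j-1}\|\le2/t_j$. Hence
\beq\label{small}
\|v_k\Sigma_k^{1/2}\|\le2K^{-1/2}\,,\qquad\|v_k\|\le2/K\,.
\eeq
By the Cauchy--Schwarz inequality for matrices,
\begin{align*}
\E_{k-1}(v_k\Sigma_kv_k^\top)&\preceq F_k:=\frac{J+1}2\sum_{j=1}^{J+1}t_j^{-1}\Pi_jV_k\Pi_j\,,\\
\E_{k-1}(v_k^\top v_k)&\preceq F'_k:=(J+1)\sum_{j=0}^JR_jV_kR_j\,.
\end{align*}
The matrices $F_k$ and $F_k'$ are ${\mathcal G}_0$-measurable. If $P\succeq I\succeq V_k$, then $P^{-1}V_kP^{-1}\preceq2(P^{-1}-(P+V_k)^{-1})$, as one sees by diagonalizing $P^{-1/2}V_kP^{-1/2}$. With $P=\Sigma_k+t_jI$ we have $P+V_k=\Sigma_{k-1}+t_jI$. Summing over $k$, we get $\sum_kR_jV_kR_j\preceq2(K+t_j)^{-1}I$. Also $\sum_kV_k\preceq t_{J+1}I$. Therefore
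\beq\label{sums}
\sum_kF_k\preceq(J+1)^2I\,,\qquad\sum_kF_k'\preceq\frac{4(J+1)}K\,I\,.
\eeq

{\it Step 2: the size of $U_k$.} Let $\rho_k$ be the block row made of $I$, followed by the blocks ${\bf1}_{k<i}F_i^{1/2}/(J+1)$ for $1\le i\le m$. By \eqref{sums}, $\rho_k\rho_k^\top\preceq2I$. The blocks of the martingale $X_k=\sum_{j\le k}U_jv_j\rho_j$ are $U_{k+1}-I$ and $(U_{\min(i,k+1)}-I)F_i^{1/2}/(J+1)$. Let $\tau$ be the first $k$ with $\|X_k\|>1$. For $k\le\min(\tau,m)$, the bound $\|X_{k-1}\|\le1$ gives
\beq\label{stopped}
\|U_k\|\le2\,,\qquad\sum_{i\le k}U_iF_iU_i^\top\preceq4(J+1)^2I\,.
\eeq

We apply \eqref{freedman} to $X$ stopped at $\tau$. Its increments have norm at most $6/K$. Since $v_kv_k^\top\preceq K^{-1}v_k\Sigma_kv_k^\top$, the first predictable variation has norm at most $8(J+1)^2/K$ by \eqref{stopped}.

The second one is at most $4\sum_k\rho_k^\top F_k'\rho_k$. The norm of this sum is the squared norm of the block matrix with rows $F_k'^{1/2}\rho_k$. By \eqref{sums}, the first block column of that matrix has squared norm at most $4(J+1)/K$. The other columns form the part $k<i$ of the matrix $(F_k'^{1/2}F_i^{1/2}/(J+1))_{k,i}$, and the full matrix also has squared norm at most $4(J+1)/K$. Keeping only the part $k<i$ multiplies the norm by at most $J$ (see \cite{KP}). Indeed, dyadic splitting writes it as a sum of $J$ matrices, each a direct sum of submatrices. So both variations are $O(\ell^3/K)$, and for $K_0$ large,
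$$
\PP(\tau\le m)\le D(m+2)e^{-cK/\ell^3}\le e^{-\ell}\,.
$$

{\it Step 3: the total bracket.} Put $\Xi_k=U_kv_k\Sigma_kv_k^\top U_k^\top$. By \eqref{lyap},
$$
U_{k+1}\Sigma_kU_{k+1}^\top=U_k(\Sigma_{k-1}-Q_k)U_k^\top+\Xi_k\,.
$$
Summing over $k$ yields
\beq\label{identity}
\sum_k(U_kQ_kU_k^\top-V_k)=K(I-U_{m+1}U_{m+1}^\top)+\sum_k\Xi_k\,.
\eeq
For $k\le\tau$, \eqref{small} gives $0\preceq\Xi_k\preceq(16/K)I$. By \eqref{stopped}, $\sum_{k\le\tau}\E_{k-1}\Xi_k\preceq4(J+1)^2I\preceq(K/4)I$. Apply \eqref{freedman} to $\sum_{k\le\tau}(\Xi_k-\E_{k-1}\Xi_k)$, with $a=16/K$, $w=4$ and $x=K/4$. It follows that the event
$$
\Omega=\Big\{\tau>m,\ \Big\|\sum_k\Xi_k\Big\|\le K/2\Big\}
$$
has probability at least $1-2e^{-\ell}$. On $\Omega$, the right-hand side of \eqref{identity} has norm at most $4K$.

{\it Step 4: the error.} Fix a unit vector $y$, and put $z_k=(U_k-I)^\top y$. Then $z_{k+1}=z_k+v_k^\top(y+z_k)$. Expanding and using \eqref{lyap}, we find
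$$
z_{k+1}^\top\Sigma_kz_{k+1}=z_k^\top(\Sigma_{k-1}-Q_k)z_k+y^\top\Xi_ky+2y^\top v_k\Sigma_kz_k\,.
$$
Hence
$$
\Phi_k:=z_{k+1}^\top\Sigma_kz_{k+1}+\sum_{i\le k}z_i^\top Q_iz_i=\sum_{i\le k}y^\top\Xi_iy+2\sum_{i\le k}y^\top v_i\Sigma_iz_i\,.
$$
The last sum is a martingale. Stop it at the first $k$ with $\Phi_k>K$. Since $z_i^\top\Sigma_iz_i\le\Phi_{i-1}$, its increments are at most $2$ by \eqref{small}, and its predictable variation is at most $K(J+1)^2$ by \eqref{sums}. On $\Omega$, the inequality $\Phi_k>K$ forces this martingale to exceed $K/4$. By \eqref{freedman}, this has probability at most $2e^{-cK/\ell^2}$. A union bound over the $D$ coordinate vectors ends the proof. $\square$

\bigskip
\noindent{\bf Proof of Theorem \ref{coupling}.} We may assume that $B=1$. Put $\tilde Q_k=Q_k{\bf1}_{\|Q_k\|\le1}$, $\tilde V_k=\E(\tilde Q_k|\cF_{k-2})$ and $\Omega_k=\{\|\tilde V_k-V_k\|\le1/m\}$. Define
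$$
V_k'=(V_k+I/m){\bf1}_{\|V_k\|\le2}\,,\qquad Q_k'=V_k'+(\tilde Q_k-\tilde V_k){\bf1}_{\Omega_k}\,.
$$
Then $0\preceq Q_k'\preceq3I$ and $\E(Q_k'|\cF_{k-2})=V_k'$. By Markov's inequality, with probability at least $1-2\delta$ we have $\|\sum V_k'-V\|\le2$ and $Q_k\preceq Q_k'\preceq Q_k+2I/m$ for all $k$.

Apply Proposition \ref{feedback} to the matrices $Q_k'/3$, once for the even indices and once for the odd indices. We obtain bounded $\cF_{k-2}$-measurable matrices $U_k$. Let $M'_t=\int_0^tU_{\lceil s\rceil}\,dM_s$, so that $\langle M'\rangle_m=\sum U_kQ_kU_k^\top$. On an event $\Omega'$ of probability at least $1-C(\delta+e^{-\ell})$,
$$
\|\langle M'\rangle_m-V\|\le C_1\ell^4\,,\qquad\max_{i\le D}\,(\langle M'-M\rangle_m)_{ii}\le C_1\ell^4\,.
$$
Let $V'=V+2C_1\ell^4I$. Let $\varrho$ be the first time at which $V'-\langle M'\rangle$ is singular, with $\varrho=m$ if there is none. On $\Omega'$ we have $\varrho=m$. With an independent standard Gaussian vector $\xi$, set
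$$
Y'=M'_\varrho+(V'-\langle M'\rangle_\varrho)^{1/2}\xi\,.
$$
For $y\in{\mathbb R}^D$, the process $\exp(i\langle y,M'\rangle+\frac12y^\top\langle M'\rangle y)$ stopped at $\varrho$ is a bounded martingale. Hence $\E(e^{i\langle y,Y'\rangle}|\cF_0)=e^{-y^\top V'y/2}$. So $Y'$ has law ${\mathcal N}(0,V')$ and is independent of $\cF_0$. On a further extension, write $Y'=Y+Y''$, where $Y$ and $Y''$ have laws ${\mathcal N}(0,V)$ and ${\mathcal N}(0,2C_1\ell^4I)$, and $Y$, $Y''$, $\cF_0$ are independent.

It remains to bound the three vectors $M_m-M'_m$, $M'_m-Y'$ and $Y''$. For any coordinate of one of them, the probability that $\Omega'$ holds and that this coordinate exceeds $x$ in modulus is at most $2e^{-cx^2/\ell^4}$. This is the exponential inequality for continuous martingales for the first vector, and the Gaussian tail bound for the other two. Taking $x=C\ell^{5/2}$ and summing over the coordinates proves the theorem. $\square$

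\end{document}
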